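\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mthm}{Main Theorem}
\newtheorem*{mcor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\renewcommand{\thesubsection}{\thesection.\alph{subsection}}
\newcommand{\C}{\mathbb C}\newcommand{\PP}{\mathbb P}\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}\newcommand{\cU}{\mathcal U}\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\pH}{{}^p\!H}\newcommand{\IC}{\mathrm{IC}}\newcommand{\IH}{\mathrm{IH}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\gr}{\operatorname{gr}}

\title{The Decomposition Theorem for local systems of infinite rank}
\author{Claude}
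\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the relative Hard Lefschetz Theorem and the Decomposition Theorem for harmonic local systems of Hilbert modules over a finite von Neumann algebra, under any proper holomorphic map from a K\"ahler manifold. On projective varieties, the coefficients may moreover be tensored with any semisimple perverse sheaf. The results apply to the $L^2$ cohomology of arbitrary Galois coverings.
\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a smooth complex projective variety and let $V$ be a semisimple complex local system of finite rank on it. C.~Sabbah \cite{Sab} proved that, for every proper holomorphic map $f$ defined on an open subset of $X$, the complex $Rf_*V$ satisfies the relative Hard Lefschetz Theorem and splits into shifted intersection complexes. The local systems that compute the $L^2$ cohomology of infinite coverings of $X$ have infinite rank, and neither this theorem nor its later extensions apply to them.

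Our purpose is to remove the restriction on the rank. Fix a von Neumann algebra $\cA$ with a faithful normal tracial state, and let $\cU$ be the algebra of operators affiliated with it. We consider local systems $F$ of finitely generated Hilbert $\cA$-modules, and put $F_\cU=F\otimes_\cA\cU$. We call $F$ \emph{harmonic} if it carries a pluriharmonic metric (\S\ref{s:complete}). By K.~Corlette's theorem \cite{Co}, on a compact K\"ahler manifold this is so for
\[
F=V\otimes L^2(\cA)_\rho,
\]
where $V$ is semisimple of finite rank and $\rho$ is \emph{any} homomorphism from the fundamental group to the unitary group of $\cA$. Sheaves of $\cU$-modules need not have finite length, so we call an object \emph{semisimple} if all its subobjects are direct summands.

\begin{mthm}[Decomposition Theorem]\label{m1}
Let $X$ be a K\"ahler manifold of dimension $n$, with K\"ahler class $\eta$, and let $F$ be a harmonic local system of Hilbert $\cA$-modules on $X$. Let $f:X\to Y$ be a proper holomorphic map to a complex manifold. Put $K=Rf_*F_\cU[n]$ and $P^j=\pH^j(K)$. Then
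\begin{enumerate}
\item $\eta^j:P^{-j}\to P^j$ is an isomorphism for every $j\ge0$;
\item $K\simeq\bigoplus_jP^j[-j]$;
\item each $P^j$ is a locally finite direct sum of intersection complexes $\IC_Z(\cL)$, where $Z\subset Y$ is an irreducible closed analytic subset and $\cL$ is a local system of finitely generated projective $\cU$-modules on a dense Zariski open subset of $Z$;
\item if $X$ is compact, the local systems $\cL$ and the perverse sheaves $P^j$ are semisimple.
\end{enumerate}
\end{mthm}

\begin{mthm}[Singular coefficients]\label{m2}
Let $f:X\to Y$ be a morphism of complex projective varieties and let $\eta$ be an ample class on $X$. Let $Q$ be a semisimple perverse sheaf of finite-dimensional $\C$-vector spaces on $X$. Let $F$ be a local system of Hilbert $\cA$-modules on $X$ whose pull-back to every smooth projective variety is harmonic. Then all of {\rm(1)--(4)} hold for $K=Rf_*(Q\otimes_\C F_\cU)$.
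\end{mthm}

\begin{mcor}[Vanishing cycles]
Let $F$ be harmonic on a smooth projective variety of dimension $n$, and let $f$ be a proper holomorphic map from an open subset to a disc. The graded pieces of the monodromy filtrations of ${}^p\psi_fF_\cU[n]$ and ${}^p\phi_fF_\cU[n]$ are semisimple.
\end{mcor}

The proofs are completed in \S\S\ref{s:main} and \ref{s:fourier}.

\begin{rems}\leavevmode
\begin{enumerate}
\item For $\cA=\C$, Main Theorem \ref{m1} and the Corollary contain the two main theorems of \cite{Sab}. We claim no new statement in finite rank. There the subject begins with \cite{BBD} and M.~Saito \cite{Sa1,Sa2}. T.~Mochizuki treated all semisimple perverse sheaves \cite{Mo1} (see also \cite{Dr}), irregular $\cD$-modules \cite{Mo2}, and K\"ahler morphisms \cite{Mo3}. C.~Wei and R.~Yang \cite{WY} gave another proof of Sabbah's theorem for projective manifolds.

\item Take for $\cA$ the von Neumann algebra of the group $\Gamma$ of a Galois covering of $X$, and $F=\ell^2(\Gamma)$. The covering need not come from $Y$, and $\Gamma$ need not be residually finite. When $Y$ is a point, Main Theorem \ref{m2} is the Hard Lefschetz Theorem for $L^2$ cohomology with coefficients in $Q$, for instance for the $L^2$ intersection cohomology of a singular variety.

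The closest earlier results are M.~Gromov's Lefschetz theorem for $L^2$ harmonic forms \cite{Gr} and P.~Dingoyan's mixed Hodge structures modulo torsion \cite{Di}. P.~Eyssidieux \cite{Ey} constructed $L^2$ cohomology for constructible sheaves and proposed an $L^2$ theory of Hodge modules. We know of no earlier Decomposition Theorem in this setting.

\item The passage to $\cU$ is necessary. For the universal covering of an elliptic curve, $H^0(X,\ell^2(\Gamma))=0$ while $H^2(X,\ell^2(\Gamma))\ne0$.

\item Assertion (4) fails for local systems of bare Hilbert spaces. Let $V$ be the uniformizing local system of rank two on a curve of genus $\ge2$, and let $\Gamma$ be the fundamental group. A flat line in $V$ over the upper half-plane defines a closed flat subbundle of $V\otimes\ell^2(\Gamma)$. The diagonal entries of a bounded flat projection onto it would give a rank one projection of $\C^2$ with bounded $\mathrm{SL}_2(\mathbb R)$-conjugates, and there is none.

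\item We do not know whether the semisimplicity of $F_\cU$ can replace the existence of a harmonic metric in infinite rank. Irregular singularities are not considered.
\end{enumerate}
\end{rems}

Twistor $\cD$-modules rest on coherence, which is lost in infinite rank. We draw instead on three sources:
\begin{enumerate}
\item C.~Simpson's K\"ahler identities \cite{Si2}, used on complete manifolds as in \cite{Gr} and modulo torsion as in \cite{Di};
\item the idea, taken from \cite{CC}, of reaching the Decomposition Theorem through cyclic coverings (that paper concerns sheaves of geometric origin on algebraic varieties);
\item the reduction of (3) to the nondegeneracy of intersection forms, and of (4) to smooth families, due to M.~A.~de~Cataldo and L.~Migliorini \cite{dCM}.
\end{enumerate}
The main step is local on $Y$. We realize the vanishing cycles of $P^j$ as an eigenspace in the cohomology of a cyclic covering $W$ of a neighbourhood of a fibre. On this eigenspace, cohomology and compactly supported cohomology agree. It is therefore a direct summand of the space of $L^2$ harmonic forms for a complete K\"ahler metric on $W$, and it inherits the Hard Lefschetz property. That space never has to be computed.

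Section \ref{s:hodge} contains the Hodge theory, and Section \ref{s:local} the local step. Section \ref{s:family} proves semisimplicity for smooth families. Main Theorem \ref{m1} follows in Section \ref{s:main}. In Section \ref{s:fourier}, a Fourier transform reduces Main Theorem \ref{m2} to Section \ref{s:family}.

\setcounter{section}{-1}
\section{Preliminaries}

\subsection{Coefficients}\label{s:coeff}
A \emph{Hilbert module} is a right $\cA$-module isomorphic to $pL^2(\cA)^r$, for a projection $p\in M_r(\cA)$. Morphisms are bounded $\cA$-linear maps. The endomorphisms of a Hilbert module carry a finite faithful trace $\tr$. For any right $\cA$-module $A$, put $A_\cU=A\otimes_\cA\cU$, and call the kernel of $A\to A_\cU$ the \emph{torsion} of $A$. The following facts are classical (see \cite[Ch.~6 and 8]{Lu}).
\begin{itemize}
\item $\cU$ is the Ore localization of $\cA$ at its non-zero-divisors, so $A\mapsto A_\cU$ is exact.
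\item $\cU$ is von Neumann regular. Finitely generated projective $\cU$-modules are stable under kernels, cokernels and extensions.
\item A Hilbert module $H=pL^2(\cA)^r$ has no torsion, and $H_\cU=p\,\cU^r$. A morphism with dense image becomes surjective over $\cU$. Closed submodules of $H$ correspond bijectively to finitely generated submodules of $H_\cU$.
\end{itemize}
Hence the reduced cohomology $\overline H{}^k$ of a complex of Hilbert modules is $H^k$ modulo torsion.

\subsection{Perverse sheaves}
A bounded complex of sheaves of $\cU$-modules is \emph{constructible} if its cohomology sheaves are locally constant, with finitely generated projective stalks, along the strata of a complex analytic Whitney stratification. The usual functors are computed locally by finite triangulations, so they preserve constructibility. The perverse $t$-structure is obtained by gluing.

Forgetting $\cU$ gives a weakly constructible complex of $\C$-vector spaces. This operation commutes with the usual functors and detects isomorphisms and perversity. We may thus use \cite[\S10.3]{KS} and \cite[Ch.~6]{Sch}, which do not require finite-dimensional stalks. Vanishing cycles, restriction to normal slices and the Fourier--Sato transform are $t$-exact after the usual shifts, and Artin's vanishing theorem holds.

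Subobjects and finite sums of semisimple objects are semisimple. If $\cL$ is semisimple, so is $\IC(\cL)$. Indeed, a subobject $P'$ is generically $\cL'$, with $\cL=\cL'\oplus\cL''$. Intersection complexes have no subobject or quotient with smaller support, so $P'$ maps to zero in $\IC(\cL'')$ and onto $\IC(\cL')$.

\subsection{Duality}\label{s:dual}
Let $F^*$ be the Hermitian dual of $F$. On a compact triangulated pair, the cohomology of $F$ is that of a finite complex of Hilbert modules. It therefore commutes with $(\ )_\cU$ and has a reduced version. The same holds for the tensor product of $F$ with a constructible complex of finite rank. Poincar\'e--Verdier duality is a homotopy equivalence of such complexes, since it is defined over the group ring of the fundamental group.

In particular, let $W$ be a complex $n$-manifold diffeomorphic to the interior of a compact manifold with boundary, and let $E\subset W$ be a compact analytic subset. Then the pairings
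\[
\overline H{}^k_c(W,F)\times\overline H{}^{2n-k}(W,F^*)\to\C,\qquad
\overline H{}^k_E(W,F)\times\overline H{}^{2n-k}(E,F^*)\to\C
\]
are perfect.

\section{Hodge theory for harmonic local systems}\label{s:hodge}

\subsection{Complete manifolds}\label{s:complete}
A metric $h$ on $F$ is given, in flat trivializations, by norm-smooth maps to the positive invertible endomorphisms of the fibre. Write the flat connection as $\partial_h+\bar\partial_h+\theta+\theta^*$, with $\partial_h+\bar\partial_h$ unitary and $\theta$ of type $(1,0)$. Put
\[
\cD_0=\bar\partial_h+\theta,\qquad \cD_\infty=\partial_h+\theta^*,\qquad \cD_z=\cD_0+z\cD_\infty\quad(z\in\C).
\]
The metric is \emph{pluriharmonic} if $\cD_0^2=0$. This condition is stable under pull-back. It implies that $\nabla_z=\partial_h+\bar\partial_h+z^{-1}\theta+z\theta^*$ is flat for $z\ne0$. Call $F_z$ the corresponding local system; thus $F_1=F$ and $F_{-1}=F^*$. If $\iota_z$ denotes multiplication by $z^{-p}$ on $(p,q)$-forms, then $\iota_z\cD_z=\nabla_z\iota_z$.

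Let $(W,\omega)$ be a K\"ahler manifold of dimension $n$, let $L=\omega\wedge$, and let $\Lambda$ be its adjoint. By Simpson's identities \cite[\S2]{Si2}, \cite[\S2.2]{Sab}, the operators $\cD_0$ and $\cD_\infty$ have the same Laplacian $\Delta$, which commutes with $L$ and $\Lambda$. Moreover $\cD_0^*$ anticommutes with $\cD_\infty$, and the Laplacian of $\cD_z$ is $(1+|z|^2)\Delta$. These local computations do not involve the rank. G\aa rding's inequality and elliptic regularity also remain valid, because the principal symbol is scalar and Plancherel's formula holds for functions with values in a Hilbert space.

Assume that $\omega$ is complete. Let $\cH=\bigoplus_k\cH^k$ be the space of $L^2$ forms killed by $\Delta$, and let $\Pi$ be the orthogonal projection onto it. The usual cut-off argument \cite[\S1.1]{Gr} shows, for all $z\in\C\cup\{\infty\}$, that:
\begin{itemize}
\item harmonic forms are killed by $\cD_z$ and $\cD_z^*$;
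\item $\Pi\cD_z\beta=0$ whenever $\beta$ and $\cD_z\beta$ are $L^2$;
\item if $\alpha$ is $L^2$ and $\cD_z\alpha=0$, then $\alpha-\Pi\alpha$ is an $L^2$ limit of forms $\cD_z\beta$, with $\beta$ smooth and compactly supported.
\end{itemize}
The bounded operators $L$ and $\Lambda$ commute with $\Pi$, so $L^j:\cH^{n-j}\to\cH^{n+j}$ is a topological isomorphism. Put
\[
B(\alpha,\beta)=\int_Wh(\alpha\wedge\overline{\iota_{-1}\beta}).
\]
By Weil's formula for the Hodge star, $B(\alpha,\beta)=(\alpha,\star\beta)_{L^2}$. Here $\star$ sends $L^a\gamma$, for $\gamma$ primitive of degree $k$, to $L^{n-k-a}\gamma$ multiplied by a nonzero constant depending only on $n,k,a$.

\begin{lem}\label{l:pol}
Let $J\subset\cH$ be a closed graded subspace such that $LJ\subset J$ and $L^jJ^{n-j}$ is dense in $J^{n+j}$ for all $j\ge0$. Then $\cH=J\oplus\{\beta: B(J,\beta)=0\}$.
\end{lem}
\begin{proof}
Since $L^j$ is bicontinuous, $L^jJ^{n-j}=J^{n+j}$. Hence $J$ contains the Lefschetz components of its elements. It is thus stable under $L$ and $\Lambda$, and so is $J^\perp$. The $B$-orthogonal of $J$ is therefore $\star^{-1}J^\perp=J^\perp$.
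\end{proof}

\subsection{Restriction to a compact analytic subset}
The next lemma is a version of Dingoyan's $\partial\bar\partial$-lemma modulo torsion \cite{Di}.

\begin{lem}\label{l:ddbar}
Let $W$ be compact and let $\cE$ be the space of smooth $F$-valued forms. A $\cD_z$-closed element of $\cE_\cU$ is $\cD_z$-exact if and only if it is killed by $\Pi$. An element killed by $\cD_0$, $\cD_\infty$ and $\Pi$ lies in $\cD_0\cD_\infty\cE_\cU$.
\end{lem}
\begin{proof}
Let $A$ be the spectral subspace of $\Delta$ for $[0,1]$. Its elements are smooth, and their first Sobolev norm is bounded by a fixed multiple of their $L^2$ norm. Cover $W$, with bounded overlap, by small cubes in flat charts. By Poincar\'e's inequality, the $\cA$-linear map sending $\alpha\in A$ to the mean values of its coefficients on these cubes is bounded below. So $A$ is a Hilbert module.

On $A\ominus\cH$, the operator $\Delta$ is injective with dense image, hence bijective over $\cU$. On the smooth forms orthogonal to $A$ it is already bijective. Thus $\Delta$ has an inverse $G$ on $\ker\Pi\subset\cE_\cU$, which commutes with the $\cD_z$ and their adjoints. The first assertion follows. For the second, combine $\alpha=\cD_0\cD_0^*G\alpha$ and $\alpha=\cD_\infty\cD_\infty^*G\alpha$ to get $\alpha=-\cD_0\cD_\infty\cD_0^*\cD_\infty^*G^2\alpha$.
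\end{proof}

We deduce an analogue of \cite[Prop.~8.2.5]{De1}.

\begin{prop}\label{p:restr}
Let $E$ be a compact analytic subset of a K\"ahler manifold $W$, and let $Z\to E$ be a holomorphic surjection from a compact K\"ahler manifold. Let $\alpha$ be a smooth $F$-valued form on $W$ killed by $\cD_0$ and $\cD_\infty$. For $z\in\C^*$, the class of $\iota_z\alpha$ vanishes in $H^*(E,F_z)_\cU$ if and only if it vanishes in $H^*(Z,F_z)_\cU$. This condition does not depend on $z$.
\end{prop}
\begin{proof}
By Lemma \ref{l:ddbar}, vanishing on $Z$ means $\Pi(\alpha|_Z)=0$, which does not involve $z$. Suppose that it holds. Choose a projective modification $\pi$ of a neighbourhood of $E$, with smooth source, such that $\pi^{-1}(E)$ is a union of compact K\"ahler submanifolds $E_a$ with smooth intersections $E_I$. The trace map splits $F_z\to R\pi_*\pi^*F_z$, so it suffices to prove vanishing on $\pi^{-1}(E)$.

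A resolution of a component of $E_a\times_EZ$ maps onto $E_a$. Pull-back by a surjection of compact K\"ahler manifolds is injective on cohomology with any local coefficients: multiply by a power of a K\"ahler class and integrate along the fibres. Hence $\Pi(\alpha|_{E_a})=0$.

The cohomology of $\pi^{-1}(E)$ is computed by the double complex $\bigoplus_I\cE(E_I)_\cU$, with differentials $\cD_z$ and the \v Cech differential $\delta$. Suppose that $\alpha_p$ is a \v Cech $p$-cochain killed by $\delta$, $\cD_0$, $\cD_\infty$ and $\Pi$, as $\alpha_0=(\alpha|_{E_a})$ is. Write $\alpha_p=\cD_0\cD_\infty\beta=\cD_z\cD_\infty\beta$. Up to sign, $\alpha_p$ is cohomologous to $\alpha_{p+1}=\delta\cD_\infty\beta$, which has the same four properties. Since $\alpha_p=0$ for large $p$, the class of $\alpha_0$ is zero.
\end{proof}

\subsection{Tame singularities}\label{s:tame}
Let $Z$ be a compact K\"ahler manifold of dimension $n$ and let $D$ be a simple normal crossing divisor. In a chart where $D=\{x_1\cdots x_l=0\}$, put $\sigma_i=-\log|x_i|$.

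We give $Z\smallsetminus D$ a K\"ahler metric of Poincar\'e type, $\omega-\varepsilon\sum dd^c\log\log\|s_a\|^{-2}$, where the sections $s_a$ define the components of $D$. It is complete, and differs from $\omega$ by the differential of a bounded form. It is comparable, with bounds on all derivatives, to the product of the Poincar\'e metrics in $x_1,\dots,x_l$ and the Euclidean metric in the other coordinates.

Let $V$ be a local system of finite rank on $Z\smallsetminus D$ with a \emph{tame pure imaginary} harmonic metric. This means that the eigenvalues of $\theta$ are logarithmic forms with purely imaginary residues. The class is stable under duality and pull-back. We use three known results.
\begin{enumerate}
\item[(T1)] If $Z$ is projective, every semisimple $V$ has such a metric (Jost--Zuo, Mochizuki \cite{Mo1}).
\item[(T2)] The endomorphisms $\theta_i=\theta(x_i\partial_{x_i})$ for $i\le l$ and $\theta(\partial_{x_i})$ for $i>l$ are bounded, and $\theta_i+\theta_i^*=O(1/\sigma_i)$. This is Simpson's main estimate \cite{Si1}, in the uniform form of \cite{Mo1}. Interior elliptic estimates in the coordinates $\log x_i$ then bound all covariant derivatives of $\theta$ along these vector fields and their conjugates.
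\item[(T3)] The complex of sheaves on $Z$ of $V$-valued forms that are locally $L^2$ together with their differential is isomorphic to $\IC(V)[-n]$. This is \cite{CKS,KK} for variations of Hodge structure and \cite[Th.~1.3]{Mo3}, at $\lambda=1$, in general.
\end{enumerate}
Main Theorem \ref{m1} uses only the case $D=\emptyset$, $V=\C$, where these are trivial.

Let $F$ be a harmonic local system of Hilbert modules on all of $Z$. Put $\IH^k=H^{k-n}(Z,\IC(V)\otimes F)$, and let $\cH^k$ be the space of $L^2$ harmonic forms of $V\otimes F$ on $Z\smallsetminus D$.

\begin{prop}\label{p:L2}
We have $\cH^k\simeq\overline{\IH}{}^k$, and $L$ acts as the class $[\omega]$. The resulting norm on $\overline{\IH}{}^k$ depends on the K\"ahler metric only through $[\omega]$.
\end{prop}
\begin{proof}
We first show that the $L^2$ complex of $V\otimes F$ is quasi-isomorphic to that of $V$ tensored with $F$. Near a point, $F$ is constant with fibre $H$, and its metric is comparable to a constant one. Let $C_1\to C_2\to\cdots$ be the Hilbert complexes of $V$-valued $L^2$ forms with $L^2$ differential on a shrinking basis of neighbourhoods. We must compare $\varinjlim C_r\otimes H$ with $\varinjlim C_r\widehat\otimes H$.

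Let $\gamma_1,\dots,\gamma_e$ represent a basis of $H^k(\varinjlim C_r)$. The space of closed forms in $C^k_r$ is the union, over $r'$, of the first projections of the Hilbert spaces
\[
\bigl\{(\alpha,\beta,c)\in(\ker\nabla|_{C_r^k})\times C_{r'}^{k-1}\times\C^e:\ \alpha=\nabla\beta+\textstyle\sum c_i\gamma_i\ \text{in } C_{r'}\bigr\}.
\]
By Baire's theorem and the open mapping theorem, one of these projections is onto, and so has a bounded linear section. Tensoring the section with $H$ gives surjectivity on cohomology. Injectivity follows by pairing with vectors of $H$.

By (T3), the global $L^2$ cohomology is thus $\IH^k$, and $\Pi$ maps it onto $\cH^k$, which has no torsion. A class in the kernel pairs trivially with the $L^2$ cohomology of the dual local system. This pairing is that of Verdier duality, because the two agree on $Z\smallsetminus D$ as pairings of intersection complexes. So the kernel is the torsion, by \S\ref{s:dual}. The bijection $\cH^k\to\overline{\IH}{}^k$ is continuous by the closed graph theorem.

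The map $c:[\alpha]\mapsto[\iota_{-1}\alpha]$ on reduced cohomology can be computed with any $L^2$ representative killed by $\cD_0$ and $\cD_\infty$, since both classes are determined by $\Pi\alpha$. It is therefore independent of the metric. Finally, the formula $(\alpha,\beta)_{L^2}=B(\alpha,\star^{-1}\beta)$ expresses the inner product in terms of $c$, the class $[\omega]$ and the duality pairing.
\end{proof}

\section{Vanishing cycles and cyclic coverings}\label{s:local}

\subsection{The covering}
Keep the notation of Main Theorem \ref{m1}. Assume that $Y$ is a neighbourhood of $0$ in $\C^m$, and that $\{0\}$ is a stratum of a Whitney stratification for which $K$ is constructible. Let $i$ be the inclusion of $0$, and put $E=f^{-1}(0)$.

Choose a general linear form $s$, and denote by $\phi$ the stalk at $0$ of ${}^p\phi_s$. On complexes constructible for our stratification, $\phi$ is $t$-exact. On those supported at $0$, it is the stalk. Fix a Milnor tube
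\[
N=\{y\in Y: |y|<\rho,\ |s(y)|<\delta\},\qquad 0<\delta\ll\rho\ll1,
\]
and a regular value $\varepsilon\in{}]0,\delta[$ of $s\circ f$ near $f^{-1}(\overline N)$.

The monodromy $T$ of $(\psi_sK)_0=R\Gamma(E,\psi_{s\circ f}\C\otimes F_\cU)[n]$ is killed by a nonzero complex polynomial, since this is true on $\psi_{s\circ f}\C|_E$. We can therefore choose a root of unity $\chi\ne1$ such that $\chi T-1$ is invertible. Let $r$ be its order. Let $\cK$ be the extension by zero to $\C$ of the rank one local system on $\C\smallsetminus\{\varepsilon\}$ with monodromy $\chi$. Put
\[
\Phi(K')=R\Gamma(N,K'\otimes s^*\cK),\qquad\Phi_c(K')=R\Gamma_c(N,K'\otimes s^*\cK).
\]

\begin{lem}\label{l:Phi}
For $K'$ constructible for the stratification, there is a functorial isomorphism $\Phi(K')\simeq\phi(K')$. Moreover, $\Phi_c(K)\to\Phi(K)$ is an isomorphism.
\end{lem}
\begin{proof}
Let $G=Rs_*(K'|_N)$ and $G_c=Rs_!(K'|_N)$, on the disc $\DD$ of radius $\delta$. By Thom's isotopy lemma, both are locally constant away from $0$, and the cone of $G_c\to G$ is constant on $\DD$. Also $\phi(K')=\mathrm{Cone}(G_0\to G_{\varepsilon/2})[-1]$.

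We have $\Phi(K')=R\Gamma(\DD,G\otimes\cK)$. Cover $\DD$ by $\{\mathrm{Re}<2\varepsilon/3\}$ and $\{\mathrm{Re}>\varepsilon/3\}$. The cohomology of $G\otimes\cK$ is $G_0$ on the first set, zero on the second, and $G_{\varepsilon/2}$ on the intersection. The first assertion follows by Mayer--Vietoris.

Since $R\Gamma_c(\DD,\cK)=0$, we have $\Phi_c(K')=R\Gamma_c(\DD,G_c\otimes\cK)=R\Gamma_c(\DD,G\otimes\cK)$. The cone of $\Phi_c(K)\to\Phi(K)$ is thus the cohomology of $G\otimes\cK$ on a circle near $\partial\DD$. It vanishes because $\chi T-1$ is invertible.
\end{proof}

Consider the $n$-dimensional manifold
\[
W=\{(x,w)\in f^{-1}(N)\times\C:\ w^r=s(f(x))-\varepsilon\}.
\]
It is a relatively compact subanalytic open subset of a larger manifold, so \S\ref{s:dual} applies to it. The sheaf $\cK$ is an eigensheaf of $\mu_r$ in the direct image of $\C$ by $w\mapsto w^r+\varepsilon$. Denote the corresponding eigenspaces by an exponent $\chi$. Lemma \ref{l:Phi} gives isomorphisms
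\begin{equation}\label{e:M}
H_c^{n+j}(W,F_\cU)^\chi\xrightarrow{\ \sim\ }H^{n+j}(W,F_\cU)^\chi\simeq\phi(P^j),
\end{equation}
compatible with $\eta$. We call this module $M^j$.

The Stein manifold $N$ has a complete K\"ahler form $dd^c\psi$. If $\omega$ is the K\"ahler form of $X$, then
\[
\omega+f^*dd^c\psi+\sqrt{-1}\,dw\wedge d\bar w
\]
is a $\mu_r$-invariant K\"ahler form of class $\eta$ on $W$. It is complete, because $W\to N$ is proper. Let $\cH$ be the corresponding space of $F$-valued harmonic forms.

\subsection{The Lefschetz property}
\begin{prop}\label{p:HL}
There are graded maps $a:M\to\cH^\chi_\cU$ and $b:\cH^\chi_\cU\to M$ which intertwine $\eta$ and $L$ and satisfy $ba=\mathrm{id}$. Consequently $\eta^j:\phi(P^{-j})\to\phi(P^j)$ is an isomorphism.
\end{prop}
\begin{proof}
Let $a$ send the class of a compactly supported closed form $\gamma$ to $\Pi\gamma$. Let $b$ send a harmonic form to its cohomology class. The closed form $\gamma-\Pi\gamma$ is an $L^2$ limit of exact forms, so it pairs trivially with $H_c^*(W,F^*)$. By \S\ref{s:dual}, its class is torsion. Hence $ba$ is the first isomorphism in \eqref{e:M}. The Hard Lefschetz property passes from $\cH^\chi_\cU$ to its direct summand $M$.
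\end{proof}

\subsection{The intersection form}
\begin{prop}\label{p:int}
Assume that {\rm(1)} and {\rm(2)} of Main Theorem \ref{m1} hold. Then $H^0i^!P^j\to H^0i^*P^j$ is an isomorphism.
\end{prop}
\begin{proof}
Trivializing $\cK$ at $0$, we get maps $H^ji^!K\to M^j\to H^ji^*K$. Let $I^j$ be the image of the first and $R^j$ the kernel of the second. Only the summand $P^j[-j]$ of $K$ contributes to $M^j$. Applying the exact functor $\phi$ to
\[
i_*H^0i^!P^j\hookrightarrow P^j\twoheadrightarrow i_*H^0i^*P^j
\]
therefore gives
\begin{equation}\label{e:IR}
I^j=H^0i^!P^j,\qquad M^j/R^j=H^0i^*P^j.
\end{equation}
We must show that $M=I\oplus R$. Note that $\eta I\subset I$, and that $\eta^j:I^{-j}\to I^j$ is bijective by (1).

The preimage $E'$ of $E$ in $W$ consists of $r$ copies of $E$. Our two maps are the $\chi$-parts of $H^*_{E'}(W,F_\cU)\to H^*_c(W,F_\cU)$ and $H^*(W,F_\cU)\to H^*(E',F_\cU)$. For $z=\pm1$, consider the bounded map
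\[
\mathrm{res}_z:\cH^\chi\to\overline H{}^*(E',F_z)^\chi,\qquad\beta\mapsto[\iota_z\beta]|_{E'}.
\]
By \S\ref{s:dual}, harmonic projection $\overline H{}^*_{E'}(W,F)^\chi\to\cH^\chi$ is the adjoint of $\mathrm{res}_{-1}$ with respect to $B$. In particular it is bounded. The closure $J$ of its image is thus a Hilbert module with $J_\cU=a(I)$, and the $B$-orthogonal of $J$ in $\cH^\chi$ is $\ker\mathrm{res}_{-1}$.

The properties of $I$ noted above show that Lemma \ref{l:pol} applies to $J$. By Proposition \ref{p:restr}, $\ker\mathrm{res}_{-1}=\ker\mathrm{res}_1$. Hence $\cH^\chi=J\oplus\ker\mathrm{res}_1$, and over $\cU$ this reads
\[
\cH^\chi_\cU=a(I)\oplus b^{-1}(R).
\]
Since $ba=\mathrm{id}$, it follows that $I\cap R=0$ and $I+R=M$.
\end{proof}

\section{Semisimplicity for smooth families}\label{s:family}

Let $Z,D,V,F$ be as in \S\ref{s:tame}. Let $g:Z\to S$ be a holomorphic map to an irreducible compact complex space. Let $S^o\subset S$ be a smooth dense Zariski open subset over which $g$, and its restrictions to all intersections of components of $D$, are submersions. The spaces $\overline{\IH}{}^k$ of the fibres form a local system $H$ of Hilbert modules on $S^o$. Proposition \ref{p:L2} equips it with a metric.

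\begin{thm}\label{t:ss}
The local system $H_\cU$ is semisimple.
\end{thm}

\subsection{Harmonicity}
In finite rank and for $D=\emptyset$, the following lemma is due to Simpson \cite{Si3}.

\begin{lem}\label{l:harm}
The metric of $H$ is smooth. Write the flat connection as $\nabla^u+\Psi$, with $\nabla^u$ unitary and $\Psi$ self-adjoint. On every holomorphic disc in $S^o$, we have $\nabla^u(*\Psi)=0$.
\end{lem}
\begin{proof}
Call a smooth real vector field \emph{logarithmic} if it sends each local equation $x_i$ of $D$ into $x_iC^\infty$. Trivialize the family locally on $S^o$ by flows of logarithmic fields. For $z\ne0$, trivialize $V\otimes F$ along these flows by $\nabla_z$.

The iterated Lie derivatives, along logarithmic fields, of the Poincar\'e metric and of the complex structure are bounded. By (T2), the same holds for the metric of $V\otimes F$. So the $L^2$ forms on the fibres form a fixed space whose inner product varies smoothly in operator norm. The operators $\iota_z$, and the changes of trivialization from one $z$ to another, are smooth in the same sense.

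In the trivialization attached to $z$, the $\nabla_z$-closed forms and the closure of the $\nabla_z$-exact forms are fixed subspaces. It follows that the harmonic spaces of the fibres form a smooth bundle. Its identification with the quotient of these two subspaces, through $\iota_z$, gives it a flat connection $\nabla^z$, and $\nabla^1$ is that of $H$. The duality pairing and the Lefschetz operator are flat. Hence $\nabla^1$ and $\nabla^{-1}$ are adjoint, by the formula $(\alpha,\beta)_{L^2}=B(\alpha,\star^{-1}\beta)$.

Now restrict to a disc with coordinate $t$. Let $v=v'+v''$ be the type decomposition of the lift of $\partial_t$ or $\partial_{\bar t}$ given by the trivialization, and write $i_v$ for contraction. By Cartan's formula, the corresponding component of $\nabla^z$ is $\Pi$ composed with
\[
\iota_z^{-1}[\nabla_z,i_v]\iota_z=[\cD_0+z\cD_\infty,\ z^{-1}i_{v'}+i_{v''}],
\]
where the brackets are anticommutators. Thus $\nabla^z=\nabla^u+z^{-1}\Theta+z\Theta'$, where the adjointness just noted shows that $\nabla^u$ is unitary and $\Psi=\Theta+\Theta'$ is self-adjoint.

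Applied to a smooth family $\alpha$ of harmonic forms, each coefficient of this Laurent polynomial is $L^2$, because its value for every $z$ is. If $v$ lifts $\partial_{\bar t}$, then $v'$ is vertical and bounded. The coefficient of $z^{-1}$ is then $\cD_0(i_{v'}\alpha)$, which is killed by $\Pi$. So $\Theta$ has type $(1,0)$, and likewise $\Theta'$ has type $(0,1)$. The flatness of all the $\nabla^z$ gives $\nabla^u\Theta=\nabla^u\Theta'=0$, whence the lemma.
\end{proof}

\subsection{Growth at the boundary}
\begin{lem}\label{l:growth}
Let $\DD\to S$ be a holomorphic disc whose punctured disc $\DD^*$ maps to $S^o$, and put $\sigma=-\log|t|$. Radial parallel transport in $H$, from a fixed circle to $t$, has norm $O(\sigma^C)$ for some $C$.
\end{lem}
\begin{proof}
Resolve the closure of $Z\times_S\DD^*$ in $Z\times\DD$, without changing it over $\DD^*$, so that the central fibre and the preimage of $D$ form a simple normal crossing divisor. After shrinking $\DD$, its complement has a metric of Poincar\'e type whose class on the fibres is $[\omega]$: the exceptional divisors lie in the central fibre. By Proposition \ref{p:L2}, we may compute norms with this metric.

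In a chart where $t=\prod_{i\in I}x_i^{m_i}$, the field $\sum_{i\in I}\sigma_i\partial_{\sigma_i}$ lifts $\sigma\partial_\sigma$. It is bounded, together with its covariant derivative, for the Poincar\'e metric. By (T2), the endomorphism obtained by evaluating $\theta+\theta^*$ on it is bounded. A smooth partition of unity on the resolution glues these fields into a lift with the same properties.

In time $\tau$, the flow of this lift multiplies $\sigma$ by $e^\tau$. It distorts the metrics of the fibres and of $V\otimes F$ by at most $e^{C'\tau}$, hence the $L^2$ norms of forms by at most $e^{C\tau}$. The norm of a class is the infimum of the norms of its representatives, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:ss}}
We adapt Corlette's argument \cite{Co}, with the Fuglede--Kadison determinant in place of the usual one. We may assume that $Z$ is connected and dominates $S$. By \S\ref{s:coeff}, it suffices to show that the orthogonal projection $p$ onto a closed flat submodule $H'\subset H$ is flat.

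In a flat trivialization, the metric of $H'$ is given by a positive operator $\kappa$. Put $u=\tr\log\kappa$. Then
\[
du=\tr(\kappa^{-1}d\kappa)=-2\tr(p\Psi),
\]
so $u$ is well defined up to additive constants. Put $\beta=(1-p)\Psi p$. The flatness of $H'$ gives $\nabla^up=-\beta-\beta^*$. On a holomorphic disc with real coordinates $t_1,t_2$, Lemma \ref{l:harm} then yields
\begin{equation}\label{e:psh}
(\partial_1^2+\partial_2^2)u=4\tr(\beta_1^*\beta_1+\beta_2^*\beta_2)\ge0.
\end{equation}
Thus $u$ is plurisubharmonic.

Choose a modification $Z'\to Z$, with $Z'$ compact K\"ahler, in which the preimage of $S\smallsetminus S^o$ is a normal crossing divisor, and pull $u$ back. In a chart where this divisor is $\{x_1\cdots x_l=0\}$, there are real numbers $c_i$ such that $u_0=u-\sum c_i\arg x_i$ is single-valued.

On each punctured coordinate disc, $u_0$ is subharmonic and bounded above by $O(\log\sigma_i)$, by Lemma \ref{l:growth}. It is therefore bounded by its maximum on the boundary circle. Applying this in each variable, we see that $u_0$ is bounded above, so it extends as a plurisubharmonic function.

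The globally defined form $d^cu$ is thus locally integrable on $Z'$. Since $d^c\arg x_i$ is a multiple of $d\log|x_i|$, the differential of $d^cu$ as a current is locally $dd^cu_0$, which is positive. An exact positive current on a compact K\"ahler manifold is zero. By \eqref{e:psh} and the faithfulness of the trace, $\beta=0$. Then $\nabla^up=0$ and $[\Psi,p]=0$, so $p$ is flat.\qed

\section{The decomposition theorem}\label{s:main}

We prove Main Theorem \ref{m1}. Fix a Whitney stratification of $Y$, with connected strata, for which $K$ is constructible. Let $S$ be a stratum of dimension $d$, and choose locally a holomorphic retraction onto $S$. By Sard's theorem, its fibre $Y'$ over a general point $y\in S$ is a normal slice whose preimage $X'$ is smooth of dimension $n-d$, or empty.

Restriction to $Y'$ followed by the shift $[-d]$ is $t$-exact, and sends $K$ to the analogous complex for $X'\to Y'$. The point $y$ is a stratum of $Y'$, so Section \ref{s:local} applies there.

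\subsection{Proof of (1) and (2)}
Suppose that the kernel or the cokernel of $\eta^j:P^{-j}\to P^j$ is nonzero. Take for $S$ a stratum which is open in its support. On the slice we get a nonzero perverse sheaf supported at $y$, whose image by $\phi$ is nonzero. This contradicts Proposition \ref{p:HL}. So (1) holds, and (2) follows from Deligne's criterion \cite{De2}, which is valid for any $t$-structure.

\subsection{Proof of (3)}
For each stratum $i_S:S\to Y$, the morphism of local systems $H^{-d}i_S^!P^j\to H^{-d}i_S^*P^j$ is bijective at $y$ by Proposition \ref{p:int}, hence everywhere.

Let $Y_d$ be the union of the strata of dimension $\ge d$, and let $i$ be the closed inclusion in $Y_d$ of those of dimension $d$. On $Y_d$, the composite $i_*\pH^0i^!P^j\to P^j\to i_*\pH^0i^*P^j$ is an isomorphism. So $P^j|_{Y_d}$ is the direct sum of the shifted local system $i_*\pH^0i^*P^j$ and the intermediate extension of $P^j|_{Y_{d+1}}$. Descending induction on $d$ gives (3).

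\subsection{Proof of (4)}
Let $\cL$ be the local system attached to $P^j$ and $S$. By (2) and (3), it is a direct summand of $(R^kf_*F_\cU)|_S$, where $k=n-d+j$. Resolve the components of $f^{-1}(\overline S)$ to get a compact K\"ahler manifold $Z$ with a map $g:Z\to\overline S$. On a dense Zariski open subset of $S$ over which $g$ is smooth, consider the composite
\[
\cL\to R^kf_*F_\cU\to R^kg_*F_\cU .
\]

By \eqref{e:IR} and the surjectivity of $b$, every element of $\cL_y$ is, after multiplication by a unit of $\cU$, the restriction to $f^{-1}(y)$ of the class of a harmonic form on $W$. On one sheet of $W$, this is a form killed by $\cD_0$ and $\cD_\infty$ on a neighbourhood of $f^{-1}(y)$ in $X'$. Proposition \ref{p:restr}, applied to $g^{-1}(y)\to f^{-1}(y)$, shows that the composite is injective. Its target is semisimple by Theorem \ref{t:ss}. Hence $\cL$ and $P^j$ are semisimple.\qed

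\section{Fourier transform and singular coefficients}\label{s:fourier}

The reduction of this section was suggested by \cite{CC}, and we claim no originality for it in finite rank.

\subsection{The transform}
Let $Y\subset\PP^m$, let $\mathbb V^*$ be the space of quartic forms, and let $\widehat Y\subset\mathbb V$ be the cone over the Veronese image of $Y$. Then $q:\widehat Y\smallsetminus0\to Y$ is the complement of the zero section in $\cO(-4)$. The squaring map $\cO(-2)\to\cO(-4)$ defines a rank one local system $\cK$ on it, with monodromy $-1$ on the fibres of $q$.

For $K$ constructible on $Y$, let $\widehat K$ be the extension by zero of $q^*K[1]\otimes\cK$ to $\mathbb V$. It is also the full direct image, since $Rq_*\cK=0$. So $K\mapsto\widehat K$ is $t$-exact, and it is fully faithful on perverse sheaves because $q$ is smooth with connected fibres. The Fourier--Sato transform, suitably shifted, is a $t$-exact equivalence on monodromic complexes \cite[\S\S3.7 and 10.3]{KS}. Let $\mathbf F(K)$ be the transform of $\widehat K$.

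The stalk of the transform at $\xi\in\mathbb V^*$ is the compactly supported cohomology of $\{\mathrm{Re}\,\xi\le0\}$. The part $\{\xi=0\}$ contributes nothing, as the monodromy is $-1$. The rest is the product of $\{\xi=-1\}$ and a closed half-plane with its origin removed. Hence, up to fixed shifts and in families over $\mathbb V^*$,
\begin{equation}\label{e:F}
\mathbf F(K)_\xi=R\Gamma_c(\{\xi=-1\},\widehat K)=R\Gamma(Y_\xi,K)^-.
\end{equation}
Here $Y_\xi=\{w^2=-\xi\}$ is the double covering of $Y$ branched along $\xi$, and the exponent denotes the anti-invariant part.

\begin{lem}\label{l:F}
For $P$ perverse, $\mathbf F(P)$ is the intermediate extension of its generic local system.
\end{lem}
\begin{proof}
The largest subobject or quotient of $\mathbf F(P)$ supported on a proper conic subvariety is monodromic. It is therefore the transform of a monodromic subobject or quotient $P'$ of $\widehat P$. By functoriality, $P'$ also has monodromy $-1$, so the first equality in \eqref{e:F} applies to it. We show that, if $P'\ne0$, its transform has a nonzero generic stalk.

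Let $U$ be a small ball around a general point of a component of the projectivized support of $P'$, and let $d$ be its dimension. Over $U$ we have $P'=A\otimes\cK[d+1]$, with $A\ne0$ constant. If $d=0$ the assertion is clear.

Otherwise choose affine coordinates, centred at this point, whose first $d$ are coordinates on $U$. Take $\xi$ general and close to $x_1^3+x_2^2+\dots+x_d^2$. The double covering $U_\xi$ of $U$ is a Milnor fibre of the singularity $A_2$. Its middle homology is anti-invariant, since $U$ is contractible, and its intersection form is nonzero. So the map $H^d_c(U_\xi,A)^-\to H^d(U_\xi,A)^-$ is nonzero. This map factors through the compactly supported cohomology of $P'$ on $\{\xi=-1\}$, which is therefore nonzero.
\end{proof}

The functor sending $P$ to the generic local system of $\mathbf F(P)$ is thus exact and fully faithful. If this local system is semisimple, so is $P$, since a retraction onto a subobject lifts. A semisimple $P$ is a sum of intersection complexes of semisimple local systems, by splitting off subobjects with smaller support.

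\subsection{Proof of Main Theorem \ref{m2}}
\subsubsection*{The normal crossing case}
Assume that $X$ is smooth of dimension $n$ and that $Q=\IC(V)$, with $V$ semisimple on the complement of a simple normal crossing divisor $D$. Give $V$ the metric of (T1). The family of double coverings
\[
Z_\xi=\{(x,w):w^2=-\xi(f(x))\},\qquad\xi\in\mathbb V^*,
\]
has total space smooth over $X$. Compactify it to a smooth projective variety mapping to $X$ and to the projective closure of $\mathbb V^*$, in which the preimage of $D$ has simple normal crossings.

By \eqref{e:F} and $t$-exactness, the generic local system of $\mathbf F(P^j)$ has stalks $\IH^{n+j}(Z_\xi)^-_\cU$, with coefficients in $V\otimes F$. It is semisimple by Theorem \ref{t:ss}, which gives (3) and (4). The class $\eta$ remains ample on $Z_\xi$, so these stalks satisfy the Hard Lefschetz Theorem by Proposition \ref{p:L2}. This gives (1), hence (2).

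\subsubsection*{Assertions (2)--(4) in general}
We may assume that $Q$ is simple. Choose a resolution $\pi$ of its support on which its generic local system $V$ is defined away from a simple normal crossing divisor. By the previous case with $\cA=\C$, the sheaf $Q$ is a direct summand of $R\pi_*\IC(V)$. By the projection formula, $K$ is a direct summand of $R(f\pi)_*(\IC(V)\otimes\pi^*F_\cU)$. Properties (2)--(4) pass to direct summands.

\subsubsection*{Assertion (1) in general}
We prove it by induction on $j$, for all closed subvarieties $X\subset Y\times\PP^e$, with $\eta$ the hyperplane class.

For $j=1$, let $p:\widetilde X\to X$ be the total space of $\cO(-1)$. The natural map $\pi:\widetilde X\to Y\times\C^{e+1}$ is proper, and it is an embedding away from the zero section. It extends to the projective completion of $\cO(-1)$. By (2) and (3), the complex $K'=R\pi_*p^*(Q\otimes F_\cU)[1]$ is thus a sum of shifted intersection complexes. Those not supported on $Y\times0$ are unshifted. Hence $\pH^0i^!K'\to\pH^0i^*K'$ is an isomorphism, where $i$ is the inclusion of $Y\times0$. This map is multiplication by the Euler class, that is, $-\eta:P^{-1}\to P^1$.

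For $j\ge2$, consider the universal hyperplane section of $X$. It is a projective bundle over $X$, so the shifted pull-back of $Q$ to it is semisimple. Let $P'^l$ be the perverse direct images on $Y\times\check\PP^e$ of this pull-back tensored with $F_\cU$. By Artin's theorem, the restriction and Gysin maps identify $P'^{1-j}$ and $P'^{j-1}$ with the shifted pull-backs of $P^{-j}$ and $P^j$. Under these identifications, $\eta^{j-1}$ corresponds to $\eta^j$. The induction hypothesis concludes the proof.\qed

\subsection{Proof of the Corollary}
We have ${}^p\psi_fF_\cU[n]={}^p\psi_f\C[n]\otimes F_\cU$, compatibly with the monodromy filtration, and likewise for ${}^p\phi_f$. The graded pieces of ${}^p\psi_f\C[n]$ and ${}^p\phi_f\C[n]$ are semisimple perverse sheaves on the projective variety $f^{-1}(0)$, by \cite{Sa1} or \cite{Sab}. Apply Main Theorem \ref{m2} to the identity map of this variety.\qed

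\end{document}
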